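\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Hyp}{\mathbb H}
\newcommand{\XX}{\mathbb X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\Teich}{\mathcal T}
\newcommand{\mm}{\mathbf m}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Local topology with compressible boundary]{Local topology in deformation spaces of hyperbolic 3-manifolds with compressible boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact hyperbolizable 3-manifold, whose boundary may be compressible. We show that $AH(M)$ is locally connected at every quasiconformally rigid point and at every minimally parabolic point. In particular, Schottky space does not self-bump at a maximal cusp. We also characterize convergence to these points in terms of conformal boundaries.
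\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a compact, oriented, hyperbolizable 3-manifold with nonabelian fundamental group, and $AH(M)$ is the space of conjugacy classes of discrete faithful representations of $\pi_1(M)$ in $\mathrm{PSL}(2,\C)$. This space can fail to be locally connected, and one would like to know where.

A point $\tau\in AH(M)$ is \emph{quasiconformally rigid} if the conformal boundary of $N_\tau=\Hyp^3/\tau(\pi_1(M))$ is a union, possibly empty, of thrice-punctured spheres. Brock, Bromberg, Canary, Lecuire and Minsky \cite{II} established local connectivity at such points when $\partial M$ is incompressible. We remove that hypothesis.

\begin{theorem}\label{main}
For every $M$, the space $AH(M)$ is locally connected at each quasiconformally rigid point.
\end{theorem}

We prove a stronger property at a larger set of points. Call $\tau$ \emph{uniquely approachable} if each neighborhood $U$ of $\tau$ contains a neighborhood $U'$ such that any two points of $U'\cap\Int AH(M)$ are joined by a path in $U\cap\Int AH(M)$. This says that components of the interior neither bump nor self-bump at $\tau$.

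\begin{theorem}\label{unique}
Suppose that $\tau\in AH(M)$ satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] Each component of the conformal boundary of $N_\tau$ is either a thrice-punctured sphere or a closed surface whose component subgroup is quasifuchsian.
\item[(b)] $\tau$ is minimally parabolic: $N_\tau$ has no rank one cusp.
\end{enumerate}
Then $\tau$ is uniquely approachable, and $AH(M)$ is locally connected at $\tau$.
\end{theorem}

For example, the closure of Schottky space is locally connected at every purely loxodromic group and at every maximal cusp. Maximal cusps are dense in its boundary \cite{CCHS}.

The proof identifies the sequences which converge to $\tau$. Replace $M$ by a relative compact core of $N_\tau$, and let $\partial_0M$ be its non-toroidal boundary. The end invariant $\nu(\tau)$ has three parts: a multicurve $p$ recording the rank one cusps, a lamination $\lambda_W$ on each member $W$ of the set $\WW$ of degenerate sides, and a conformal structure $X_\tau$ on a union $\partial_1M$ of components of $\partial_0M$. Fix a complete marking $\mu$ of $\partial_0M$. For $X\in\Teich(\partial_0M)$ put
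\[
\mm_\alpha(X,\mu)=\max\Big\{\frac1{\ell_\alpha(X)},\ \sup_{\alpha\subset\partial Z}d_Z(X,\mu)\Big\},
\]
as in \cite{I,II}. We write $X_n\to\nu(\tau)$ if
\begin{enumerate}
\item[(i)] $\mm_\alpha(X_n,\mu)\to\infty$ for every $\alpha\in p$,
\item[(ii)] $\pi_W(X_n)\to\lambda_W$ for every $W\in\WW$, and
\item[(iii)] $X_n|_{\partial_1M}\to X_\tau$.
\end{enumerate}
Let $\Phi:\Teich(\partial_0M)\to\Int AH(M)$ be the Ahlfors--Bers map.

\begin{theorem}\label{criterion}
Let $\tau$ be as in Theorem \ref{unique}. A sequence $\rho_n$ in $\Int AH(M)$ converges to $\tau$ if and only if there is a sequence $X_n\to\nu(\tau)$ with $\rho_n=\Phi(X_n)$ for all large $n$.
\end{theorem}

\subsection*{History and prior results}

Bumping was discovered by Anderson and Canary \cite{ACpages}, and self-bumping by McMullen \cite{McM}. Bromberg and Holt \cite{BH} found self-bumping for a large class of manifolds, including handlebodies. The failure of local connectivity for surface groups is due to Bromberg \cite{Br} and Magid \cite{Mag}.

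In the positive direction, Brock, Bromberg, Canary and Minsky \cite{I} ruled out bumping at quasiconformally rigid points for all $M$. They proved unique approachability at minimally parabolic points when $\partial M$ is incompressible, and at quasiconformally rigid points when $M$ is acylindrical or a product. Ito \cite{Ito} and Ohshika \cite{Oh2} have related results for surface groups. The paper \cite{II} treats quasiconformally rigid points for all $M$ with incompressible boundary. We know of no earlier theorem excluding self-bumping in $AH(M)$ when $\partial M$ is compressible. Even for incompressible boundary, case (a) of Theorem \ref{unique} goes beyond \cite{I,II}, since it allows rank one cusps together with closed conformal boundary components.

The arguments of \cite{I,II} restrict a representation to the boundary subgroups and apply the Length Bound Theorem \cite{ELC2} for Kleinian surface groups. For a compressible component this restriction is not faithful. In addition, $\Phi$ is in general infinite-to-one, so the conformal boundary has no preferred marking in which to measure projections.

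\subsection*{Sketch of proof}

\subsubsection*{Drilling}
For $\rho$ near $\tau$, a fixed core of $N_\tau$ embeds almost isometrically in $N_\rho$. We remove from $N_\rho$ the short geodesics corresponding to $p$, and also a link in the core which blocks all compressions. The result has pinched negative curvature. This is a variant of Canary's branched cover construction \cite{Ends}.

\subsubsection*{Unknottedness}
Cores of manifolds with compressible boundary can be knotted. We show that ours is not, and this supplies the missing marking $X(\rho)\in\Phi^{-1}(\rho)$. The use of surfaces of bounded diameter for such a purpose goes back to Canary--Minsky \cite{CM}; see also Souto \cite{Souto}.

\subsubsection*{Projections}
The meridian of the cusp obtained by drilling $\alpha\in p$ is long exactly when $\alpha$ is short in $N_\rho$. We compare its length with $\mm_\alpha(X(\rho),\mu)$ by adapting the method of Futer and Schleimer \cite{FS}, who estimate the size of a cusp by distance in an arc graph. The link with the conformal boundary is Lemma \ref{ear}. It is a coarse form of Thurston's efficiency of pleated surfaces \cite{Th}, and we use it much as Minsky \cite{KGCC} uses the original. Degenerate ends are handled by an intersection estimate modeled on Bonahon's \cite{Bon}.

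\subsubsection*{Paths}
We join two approximations of $\tau$ by the paths in Teichm\"uller space built in \cite{I}. Near $\tau$, such paths can accumulate only on a countable set. They therefore cannot reach a well chosen small sphere about $\tau$. This takes the place of a compactness theorem.

\section{Background}

\subsection{Deformation spaces and ends}

Put $G=\pi_1(M)$. The space $AH(M)$ is locally compact and metrizable. Its interior consists of the geometrically finite, minimally parabolic representations, and $\Phi$ is a covering map onto one component of the interior; see \cite[Chapter 7]{CMc}. We use the Tameness Theorem \cite{Agol,CG}, the Ending Lamination Theorem \cite{ELC1,ELC2,Bow}, and the density of the interior \cite{NS,Oh1}.

A relative compact core $(M_\rho,P_\rho)$ of $N_\rho$ is always chosen with product complement in the non-cuspidal part. Its \emph{free sides} are the components of $\partial M_\rho\setminus P_\rho$. The ending lamination of a degenerate free side is minimal, filling, and supports a measure in the Masur domain \cite{Ends}. The following builds on work of Otal \cite{Otal}; see also \cite{Oh1}.

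\begin{theorem}[{Namazi--Souto \cite[\S4 and Theorem 1.4]{NS}}]\label{NS}
Let $\lambda$ be a filling Masur domain lamination on a free side $W$ of a pared manifold $(M,P)$, and let $\rho\in AH(M)$ be parabolic on $P$.
\begin{enumerate}
\item If $\lambda$ is realized by a pleated surface in $N_\rho$, so is every compact geodesic lamination containing $\lambda$.
\item Otherwise, the homotopy equivalence $(M,P)\to(M_\rho,P_\rho)$ can be chosen to map $W$ homeomorphically to a degenerate free side, and $\lambda$ to its ending lamination.
\end{enumerate}
\end{theorem}

\subsection{Subsurface projections}

For an essential subsurface $Z$ of a closed surface $S$, let $\pi_Z$ be the projection to the curve complex $\CC(Z)$, and $d_Z$ the distance between projections. For $X\in\Teich(S)$, one defines $\pi_Z(X)$ using a shortest curve which meets $Z$ essentially. This curve has uniformly bounded length unless $Z$ is an annulus. The supremum defining $\mm_\alpha$ includes the annulus about $\alpha$, for which we write $d_\alpha$. By Klarreich \cite{Kl}, curves converge in $\CC(W)$ to a minimal filling lamination $\lambda$ exactly when all their projective limits are supported on $\lambda$.

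Let $\Delta$ be a boundary component of a compact surface $Y$ of positive genus. Let $\cA(Y,\Delta)$ be the graph of essential simple arcs with at least one end on $\Delta$, in which disjoint arcs are adjacent.

\begin{theorem}[{Masur--Schleimer \cite[\S\S7, 16]{MS}}]\label{MS}
A family of pairs of vertices has bounded distance in $\cA(Y,\Delta)$ if and only if the distances $d_Z$ are uniformly bounded over all non-annular $Z\subset Y$ with $\Delta\subset\partial Z$.
\end{theorem}

Their distance formula concerns arcs with both ends on $\Delta$. It gives the ``if'' direction because every vertex of our graph is disjoint from such an arc. The other direction holds because every vertex meets every such $Z$.

We also need \cite[Lemmas 6.1 and 5.11]{I}, in the form given in \cite[\S5]{II}.

\begin{lemma}\label{paths}
Let $p$ be a multicurve on a closed, possibly disconnected, surface. Let $W$ range over the complementary components other than pairs of pants, each with a minimal filling lamination $\lambda_W$.
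\begin{enumerate}
\item There is $c>0$ with the following property. Given $J,\delta>0$, there is $h$ such that any $X$ with $\mm_\alpha(X,\mu)>h$ for all $\alpha\in p$ is joined to a point where every $\ell_\alpha<\delta$, by a path along which every $\mm_\alpha(\cdot,\mu)>J$ and every $\pi_W$ moves by at most $c$.
\item Given small $\delta>0$ and neighborhoods $U_W$ of $\lambda_W$, there are smaller neighborhoods $U'_W$ such that any two points satisfying all the conditions $\ell_\alpha<\delta$ and $\pi_W\in U_W'$ are joined by a path along which $\ell_\alpha<\delta$ and $\pi_W\in U_W$.
\end{enumerate}
\end{lemma}

\subsection{Geometric limits}

From now on $\tau$ is as in Theorem \ref{unique}, $\Gamma=\tau(G)$, and $\Lambda$ is the limit set of $\Gamma$. Each thrice-punctured sphere at infinity faces a totally geodesic boundary surface of the convex core. We call these surfaces the \emph{geodesic pants}. Let $C^+$ be $N_\tau$ minus the open regions between the geodesic pants and infinity. For quasiconformally rigid $\tau$ this is the convex core, and the next statement is then due to Anderson, Canary, Culler and Shalen \cite{ACCS}.

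\begin{proposition}\label{embeds}
If $\rho_n\in\Int AH(M)$ converges to $\tau$ and $\rho_n(G)$ converges geometrically to $\widehat\Gamma$, then $C^+$ embeds in $\Hyp^3/\widehat\Gamma$.
\end{proposition}

\begin{proof}
In case (b) the sequence is type-preserving, so $\widehat\Gamma=\Gamma$ by \cite{AC2,Cover} and tameness. Assume (a) holds and (b) does not. Let $g\in\widehat\Gamma\setminus\Gamma$. By \cite[\S2]{ACCS} and tameness, $\Lambda\cap g\Lambda$ has at most one point.

Suppose that a component $\Omega$ of $\widehat\C\setminus\Lambda$ covers a closed surface, and let $\tau(H)$ be its stabilizer. Since all component subgroups of $\Gamma$ are quasifuchsian, some compact core of $N_\tau$ embeds in $\Hyp^3/\widehat\Gamma$ and pulls back to a compact core of $N_{\rho_n}$ for large $n$ \cite{AC1}. So $H$ is a boundary subgroup for $\rho_n$. The group $\rho_n(H)$ is quasifuchsian with limit set close to $\partial\Omega$, and one of its two complementary disks contains no limit point of $\rho_n(G)$. This is the disk close to $\Omega$: as $\Gamma$ is not convex cocompact, it has a loxodromic fixed point outside $\overline\Omega$, which persists for $\rho_n$. It follows that $\Omega$ misses $g\Lambda$ and $g^{-1}\Lambda$. If $\Omega'$ is any such component and $\Omega$ meets $g\Omega'$, then $\Omega=g\Omega'$, since neither meets the boundary of the other. That would make $\Lambda\cap g\Lambda$ infinite.

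Let $Z$ be the complement in $\widehat\C$ of the open round disks covering thrice-punctured spheres. We have shown that $Z\cap gZ$ has at most one point. The set $Z$ is connected and has no cut point, so $gZ$ lies in the closure of one of the round disks and meets its boundary at most once. Hence the convex hulls of $Z$ and $gZ$ are disjoint. The first hull is the preimage of $C^+$.
\end{proof}

\section{Drilling}\label{drilling}

The phrase ``for $\rho$ near $\tau$'' will mean for all $\rho\in\Int AH(M)$ in a suitable neighborhood of $\tau$. ``Bounded'' will mean bounded independently of $\rho$.

\subsection{The limit manifold}

Choose generators $g_i$ of $G$. Consider the closed geodesics of $N_\tau$ determined by the loxodromic elements among the $g_i$ and $g_ig_j$, omitting those which lie in the geodesic pants. Let $V$ be a small compact neighborhood of their union, disjoint from the geodesic pants. A perturbation of the metric in $V$ makes these geodesics into a link $\gamma$ with a hyperbolic tubular neighborhood \cite[\S5]{Ends}. A warped product modification turns that neighborhood into cusps \cite{Drill}. We obtain a complete metric $g^\circ$ of pinched negative curvature on $N_\tau\setminus\gamma$, unchanged outside $V$.

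We measure lengths in drilled manifolds after multiplying by a fixed constant, chosen so that $g^\circ$ has curvature in $[-b^2+1,-2]$ for some $b$.

Next we fix some constants. If $Y$ is a finite area hyperbolic surface, let $Y^0$ be the complement of the cusps bounded by horocycles of length one. A \emph{track} is the image of a homotopy through loops of length at most $L_0$. By the thick-thin decomposition we can choose $L_0\ge1$, $r_0$ and $\theta_0$ so that, whenever $|\chi(Y)|\le|\chi(\partial M)|$:
\begin{itemize}
\item $Y^0$ is covered by $r_0$ tracks of essential non-peripheral loops;
\item each $\theta_0$-thick point lies on two non-commuting loops of length at most $L_0$;
\item unless $Y$ is a thrice-punctured sphere, the $\theta_0$-thick part of $Y^0$ contains a simple non-peripheral geodesic loop of length at most $L_0$.
\end{itemize}
In curvature $[-b^2,-1]$, the Margulis lemma bounds the injectivity radius from below at any point lying on two loops of bounded length which generate a nonabelian free group. Let $\theta_1$ be this bound for length $L_0$.

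Give the cusp of $\alpha\in p$ coordinates $(s,w)\in\mathbb R\times\C$ in which the hyperbolic metric is $ds^2+e^{2s}|dw|^2$ and $\alpha$ acts by $w\mapsto w+1$. Choose $\epsilon$ so small that the cusp $\{s\le\log\epsilon\}$ lies much farther than $L_0$ from the $\theta_1$-thick part and from $V$. Let $N^0_\tau$ be the complement of the interiors of these cusps and of small rank two cusps.

Choose representatives for the points of $AH(M)$ near $\tau$ continuously. A partition of unity gives smooth equivariant maps of $\Hyp^3$ which depend continuously on $\rho$ in $C^\infty_{\rm loc}$ and reduce to the identity at $\tau$. They descend to homotopy equivalences $f_\rho:N_\tau\to N_\rho$.

\begin{lemma}\label{eta}
There is $\eta>0$ such that each compact subset of the $\eta$-neighborhood of $C^+\cap N_\tau^0$ is embedded by $f_\rho$ for $\rho$ near $\tau$.
\end{lemma}

\begin{proof}
Suppose that this fails for $\eta_j\to0$. Taking limits of double points, we obtain geometric limits $\widehat\Gamma_j$, elements $h_j\in\widehat\Gamma_j\setminus\Gamma$, and points $x_j$ and $h_jx_j$ in the preimage of the $\eta_j$-neighborhood. By Proposition \ref{embeds}, both points lie within $2\eta_j$ of lifts of the geodesic pants. After multiplying $h_j$ on both sides by elements of $\Gamma$, we may assume that the points converge and that $h_j\to h$. By a diagonal argument $h$ lies in a geometric limit. It identifies two points over $C^+$, so $h\in\Gamma$. Now the nontrivial elements $h^{-1}h_j$ tend to the identity in torsion-free discrete groups containing $\Gamma$. This contradicts J\o rgensen's inequality.
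\end{proof}

Choose a relative compact core $K$ of $N_\tau^0$ which lies in this neighborhood, lies within $1/2$ of the convex core, and contains $V$ in its interior. We take its pants sides just outside the geodesic pants, its closed geometrically finite sides smooth and strictly convex, and its degenerate sides to cut off ends lying inside the convex core. Identify $M$ with $K$.

Let $K_\infty$ be $K$ together with the vertical rays into the rank one cusps which start on $K$. Extend each free side $F$, and the product end $F\times[0,\infty)$ beyond it, vertically in the same way. Write $F_k=F\times\{k\}$.

\emph{Every free side is incompressible in $K\setminus\gamma$.} This is clear for pants. A compressing disk for another side would give a nontrivial free splitting of $G$. Each $g_i$ and $g_ig_j$ would fix a point of its tree, being represented in $\gamma$, in a cusp, or in a pants side. By Serre's lemma \cite[I.6.5]{Serre}, $G$ would then fix a point, a contradiction.

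\subsection{Nearby manifolds}

For $\rho$ near $\tau$ and $\alpha\in p$, the element $\rho(\alpha)$ is loxodromic, with complex length $\kappa=\kappa_\alpha(\rho)$ close to $0$. In cylindrical coordinates $(r,\vartheta,z)$ about its axis, put
\[
s=r+\log(|\kappa|/2),\qquad w=(z+i\vartheta)/\kappa .
\]
The hyperbolic metric is $ds^2+e^{2s}|dw|^2$ up to a relative error $O(e^{-2r})$. With a suitable origin for $w$, these coordinates converge smoothly to the cusp coordinates as $\rho\to\tau$. Let $T_\alpha\subset N_\rho$ be the tube $\{s\le\log\epsilon\}$.

Fix a compact subset of $N_\tau^0$ as in Lemma \ref{eta}. For $\rho$ near $\tau$, only its points in the Margulis cusp of $\alpha$ can map near $T_\alpha$. Indeed, points of other Margulis cusps map to other thin parts. Any remaining point within distance $1$ of the geodesic pants lies on two non-commuting loops of universally bounded length, and we may assume $\epsilon$ was chosen small relative to this bound. Every other point is the center of a unit ball in $C^+\cap N_\tau^0$. This ball is embedded by $f_\rho$, so short loops at the image point pull back to $N_\tau$.

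Construct a manifold $N^\circ=N_\rho^\circ$ as follows.
\begin{enumerate}
\item Replace each tube $\{s\le\log\epsilon+1\}$ by the complete cusp with metric $ds^2+e^{2s}|dw|^2$, and interpolate over the next unit interval of $s$. Then $T_\alpha$ becomes a rank two cusp $C_\alpha$. Its group is generated by $\alpha:w\mapsto w+1$ and the meridian
\[
m:w\mapsto w+2\pi i/\kappa_\alpha(\rho).
\]
\item Perturb $f_\rho$ to a map $f$ which is the identity in the coordinates $(s,w)$ near the level $\log\epsilon$, and extend it by the identity over the cusps. Then $f$ embeds $K_\infty$.
\item Near the images of $V$ and of the geodesic pants, replace the metric by the push-forward of that of $N_\tau$, using a cutoff inside $f(K_\infty)$. In the cusps the two metrics already agree.
\item Replace $f(V)$ by $(V\setminus\gamma,g^\circ)$.
\end{enumerate}
The interpolations in (1) and (3) tend to zero smoothly as $\rho\to\tau$. So for $\rho$ near $\tau$ we have the following properties. We identify subsets of $K_\infty$ with their images.

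\begin{enumerate}
\item[(N1)] $N^\circ$ is complete, has curvature in $[-b^2,-1]$, and contains the geodesic pants as complete totally geodesic surfaces.
\item[(N2)] Given $k$ and a free side $F$ other than a pair of pants, $f$ embeds $K_\infty\cup(F\times[0,k])$, almost isometrically on $F\times[0,k]$, once $\rho$ is near enough to $\tau$.
\item[(N3)] A closed geodesic of $N^\circ$ which misses $V$ and the $C_\alpha$ is homotopically nontrivial in $N_\rho$.
\item[(N4)] Let $O$ be the exterior of the open $1$-neighborhood of the convex core of $N_\rho$, regarded as a subset of $N^\circ$. It misses $K_\infty$. Given $k$ and $W\in\WW$, it misses $W\times[0,k]$ once $\rho$ is near enough to $\tau$. A simple closed curve of length at most $L$ on the conformal boundary is homotopic through $O$ to a loop whose lengths in $N_\rho$ and $N^\circ$ are bounded in terms of $L$.
\end{enumerate}

For (N3), undo step (4) and interpolate back to the tube metric just inside $C_\alpha$. This gives a complete negatively curved metric on $N_\rho$ in which the curve is still geodesic.

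For (N4), $f$ maps compact subsets of the convex core of $N_\tau$ to within $o(1)$ of the convex core of $N_\rho$. Vertical rays correspond to radial segments toward the cores of the tubes, so convexity gives the disjointness statements. On $O$ we have $r\ge1$, so the two metrics are uniformly comparable. The nearest point retraction to $\partial O$ is uniformly Lipschitz for Thurston's projective metric on the conformal boundary. That metric is comparable to the Poincar\'e metric wherever the injectivity radius is bounded below; see \cite{Conf,BC}. Finally, a simple curve of bounded length has a representative of bounded length in such a region.

\subsection{The complement of the core}

Let $K_\rho=f(K)\cup\bigcup T_\alpha\subset N_\rho$. This is a compact core whose boundary is isotopic, across the tubes, to $f(\partial K)$. Its boundary tori cut off product cusps. Remove these and add the conformal boundary to obtain a compact manifold $\overline N$.

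Let $E$ be the closure of a component of $\overline N\setminus K_\rho$. Put $S=E\cap K_\rho$, and let $S'$ be the rest of $\partial E$. The manifold $E$ is irreducible. By excision, the chain complex of $(E,S)$ with coefficients in $\Z G$ is acyclic, hence contractible. Poincar\'e--Lefschetz duality then gives
\begin{equation}\label{hom}
H_*(E,S)=H_*(E,S')=0\quad\text{with coefficients in $\Z G$, $\Z$ or $\Z/2$.}
\end{equation}
In particular $S$ and $S'$ are connected and have the same genus. We identify $S$ with a component of $\partial_0M$.

A closed connected surface $\Sigma\subset E$ with $\chi(\Sigma)>\chi(S)$ is null-homologous mod $2$. Otherwise it would be homologous to $S$, and nondegeneracy of the cup product would make $H^1(E;\Z/2)\to H^1(\Sigma;\Z/2)$ injective. Since a compression of $S$ or $S'$ would express $[S]$ as a sum of such surfaces, both are incompressible in $E$.

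Thus the free sides are incompressible in $N^\circ$. They cut it into a piece $K^\circ$, with group $\pi_1(K\setminus\gamma)$, and pieces $E^\circ$, with groups $\pi_1(E)$. Let $\XX$ be the universal cover of $N^\circ$. A horoball covering $C_\alpha$ is cut by lifted free sides into parallel slabs, which lie alternately in lifts of $K^\circ$ and of $E^\circ$. Distinct cusps of a lifted free side have non-commuting stabilizers, and each lifted free side separates $\XX$. Therefore
\begin{equation}\label{slabs}
\text{distinct slabs of a horoball lie in distinct lifted pieces.}
\end{equation}

\begin{lemma}\label{malnormal}
The groups $\pi_1(S)$ and $\pi_1(S')$ are malnormal in $\pi_1(E)$.
\end{lemma}

\begin{proof}
First, $\pi_1(E)$ contains no $\Z^2$. Such a subgroup would lie in a cusp group of $N^\circ$. The cusps $C_\alpha$ are excluded by \eqref{slabs}. In the other cases the subgroup would preserve lifts of both $K^\circ$ and $E^\circ$, hence a lifted free side, which is impossible.

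By the annulus theorem \cite{JS}, it suffices to show that an embedded incompressible annulus $A$ with $\partial A\subset S$ is boundary parallel; the argument for $S'$ is identical. By \eqref{hom}, $\partial A$ divides $S$ into subsurfaces $S_1$ and $S_2$. One of them, say $S_1$, is an annulus, since otherwise both surfaces $S_i\cup A$ would be null-homologous mod $2$. The torus $S_1\cup A$ is compressible and does not lie in a ball, so it bounds a solid torus $R$. The Mayer--Vietoris sequence gives
\[
\Z=H_1(A,\partial A)\cong H_1(R,S_1)\oplus H_1(\overline{E\setminus R},S_2).
\]
So the finite group $H_1(R,S_1)$ vanishes, and $A$ is parallel to $S_1$.
\end{proof}

\subsection{Long ends as barriers}

Let $Q=\XX/\pi_1(E)$. It consists of $E^\circ$ together with, for each adjacent free side $F$, a piece attached along $F$ which has fundamental group $\pi_1(F)$. When (N2) applies, $F_k$ separates $Q$. The side containing this piece is said to lie \emph{below} $F_k$, and the other side \emph{above}.

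The \emph{marked cusps} of $Q$ are the components of the preimage of $\bigcup C_\alpha$ which meet $E^\circ$. By \eqref{slabs}, each has cyclic group generated by a curve of $p$. Call a connected subset of $Q$ \emph{narrow} if it is covered by $2r_0+1$ tracks of essential loops which are not homotopic into marked cusps. By the choice of $\epsilon$, such tracks miss the marked cusps.

\begin{lemma}\label{neck}
Let $F$ be a free side other than a pair of pants. Given $k\ge0$ and $L$, there is $k'>k$ such that for $\rho$ near $\tau$:
\begin{enumerate}
\item a path of length at most $L$ which starts below $F_k$, outside the marked cusps, stays below $F_{k'}$;
\item a narrow set with a point below $F_k$ lies below $F_{k'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path violating (1) has a subpath which crosses $F\times[k,k']$ and starts in a fixed compact part of $F_k$. By (N2), this is impossible for large $k'$.

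For (2) it suffices, by induction, to treat one track. By (1) we can choose $k_1>k$ so that its loops which meet $F_{k_1}$ lie above $F_k$. If the track reaches $F_{k'}$, it contains a homotopy inside $F\times[k,k']$ from a loop meeting $F_{k_1}$ to a loop meeting $F_{k'}$. Pull this homotopy back to $N_\tau\setminus\gamma$. Its loops have length at most $2L_0$ and miss the cusps. They represent an essential non-peripheral class in $F$, drawn from a finite list depending only on $k_1$.

It remains to see that such loops in one class cannot exit the end. If the class is loxodromic for $g^\circ$, they lie within bounded distance of its geodesic. If it is parabolic, a homotopy moving points a bounded distance takes each of them into a cusp. For a loop far out in the end, this homotopy stays in $F\times[0,\infty)$, and the class would be peripheral in $F$.
\end{proof}

\section{Pleated surfaces in variable curvature}

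Suppose that ideal points $\xi,\zeta$ of $\XX$ or $\Hyp^2$ carry Busemann functions $b_\xi,b_\zeta$. Let $\ell(\xi,\zeta)$ be the constant value of $b_\xi+b_\zeta$ on the geodesic joining them. It is the signed distance between the horoballs $\{b_\xi\le0\}$ and $\{b_\zeta\le0\}$.

\begin{lemma}\label{dominate}
Let $\Pi\subset\Hyp^2$ be an ideal triangle or quadrilateral. Assign distinct ideal points of $\XX$ to its vertices, and choose Busemann functions at the vertices and at their images. Suppose that $\ell$ has the same value on corresponding sides, and on diagonals is at least as large in $\Hyp^2$ as in $\XX$. Then there is a $1$-Lipschitz map $\Pi\to\XX$ which takes each side isometrically to the corresponding geodesic, preserving the Busemann functions of its ends.
\end{lemma}

\begin{proof}
Along geodesics of $\XX$, the functions $\cosh d(\cdot,y)$ and $e^{b_\xi}$ satisfy $u''\ge u$. Let $x$ lie on the geodesic $(\xi,\zeta)$ and $y$ on $(\xi',\zeta')$. Comparison with solutions of $u''=u$ gives
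\begin{align*}
2\cosh d(x,y)&\le e^{b_\xi(y)-b_\xi(x)}+e^{b_\zeta(y)-b_\zeta(x)},\\
e^{b_\xi(y)}&\le e^{\ell(\xi,\xi')-b_{\xi'}(y)}+e^{\ell(\xi,\zeta')-b_{\zeta'}(y)},
\end{align*}
and likewise for $b_\zeta(y)$, with the convention $e^{\ell(\xi,\xi)}=0$. In $\Hyp^2$ these are equalities. So the prescribed map on $\partial\Pi$ is $1$-Lipschitz. It extends over $\Pi$ by the Kirszbraun theorem of Lang and Schroeder \cite{LS} for maps from subsets of $\Hyp^2$ to complete CAT($-1$) spaces.
\end{proof}

Using mutually tangent horoballs, the lemma applies to every ideal triangle. Thurston's construction of pleated surfaces therefore works in $Q$. Let $Y$ be a surface with $\pi_1(Y)\subset\pi_1(E)$ and parabolic boundary curves, and let $d\subset Y$ be a simple non-peripheral curve. Triangulate $Y\setminus d$ ideally, send vertices to fixed points of the corresponding elements, and glue the resulting triangles. The gluing around an end shifts the Busemann function by the translation length. If $d$ is loxodromic, completion yields a finite area hyperbolic structure on $Y$ and a $1$-Lipschitz map to $Q$ taking $d$ to its geodesic. If $d$ is parabolic, we get such structures and maps for the components of $Y\setminus d$.

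Now let $q\subset p\cap S$ be a nonempty multicurve and $Y$ a component of $S\setminus q$. Each lift of a curve of $q$ to the universal cover $\widetilde S$ determines a horoball of $\XX$ covering some $C_\alpha$, and distinct lifts give disjoint horoballs. Normalize Busemann functions to vanish on their boundaries. Then each essential arc $a$ of $Y$ has a length $\ell(a)>0$. Its \emph{feet} are the points where its geodesic meets the boundaries of the horoballs at its two ends.

For an ideal triangulation $T$ of $Y$, let $\sigma_T$ be the hyperbolic structure, decorated with horocycles, whose edges have lengths $\ell(a)$, $a\in T$ \cite{Pen}. Lemma \ref{dominate} gives a $1$-Lipschitz map $\varphi:(Y,\sigma_T)\to Q$, the \emph{pleated surface along $T$}. It maps the decorating horodisks into their horoballs, so they are disjointly embedded. Each decorating horocycle therefore has length at most $2\pi|\chi(S)|$, by area. Its length is also bounded below in terms of $\epsilon$.

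\begin{lemma}\label{ear}
Let $c\subset S$ be a simple closed curve which crosses $q$ and has translation length at most $L$ on $\XX$. Pleat the components of $S\setminus q$ along triangulations containing the arcs of $c\setminus q$.
\begin{enumerate}
\item At some crossing of a lift of $c$ with a lift of $q$, the feet of the two adjacent arcs are at distance at most $2+2L$.
\item Mark some arcs of $c\setminus q$, so that of any two consecutive arcs at least one is marked. Then some marked arc has, for every $\theta>0$, length at most $C(\theta,L)$ in the $\theta$-thick part of its surface.
\end{enumerate}
\end{lemma}

An arc as in (2) crosses any geodesic segment of bounded length in a fixed thick part a bounded number of times.

\begin{proof}
Let a lift of $c$ cross the lifts $\tilde q_j$, $j\in\Z$, with $n$ crossings in a period. Let $\xi_j$ be the center of the horoball of $\tilde q_j$, and put $e_j=(\xi_j,\xi_{j+1})$. Let $\zeta$ be a fixed point of $c$ at infinity. It differs from every $\xi_j$, since $c$ does not commute with the stabilizer of $\tilde q_j$. Parametrize the geodesic $v_j$ from $\xi_j$ to $\zeta$ by the height $h=-b_\zeta$.

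Let $H_j$ be the height of the horosphere at $\zeta$ in the mutually tangent triple at $\zeta,\xi_j,\xi_{j+1}$. Lemma \ref{dominate} gives two facts. If $h\ge H_j$, then $d(v_j(h),v_{j+1}(h))\le1$. If $h\le H_j$, then $v_j(h)$ is within $1$ of the point of $e_j$ with the same value of $b_{\xi_j}$, and likewise for $v_{j+1}(h)$ and $b_{\xi_{j+1}}$. The points of $e_j$ so obtained form two halves which cover $e_j$.

We have $H_{j+n}=H_j+t$ with $|t|\le L$. Choose a marked index $i$ minimizing $H_i-it/n$. Then $H_j\ge H_i-|j-i|L$ for all marked $j$.

For (1), mark all arcs. The horoballs at the ends of $e_i$ are disjoint, so at least one foot lies in the half of $e_i$ belonging to its own end. Say this end is $\xi_i$. The foot is within $1$ of a point $v_i(h)$ with $h\le H_i$ and $b_{\xi_i}=0$. Since $h-L\le H_{i-1}$, the point $v_i(h-L)$ is within $1+L$ of the foot of $e_{i-1}$. This proves (1).

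For (2), take a point of $e_i$, say within $1$ of $v_i(h)$ with $h\le H_i$. If $i-1$ is marked or $h\le H_{i-1}$, then $v_i(h)$ is within $1+L$ of $e_{i-1}$. Otherwise $v_i(h)$ is within $1$ of $v_{i-1}(h)$. This point is within $1+2L$ of $e_{i-2}$, because $i-2$ is marked. Thus $e_i$ lies within $R=3+2L$ of the union of the $e_j$ with $0<|j-i|\le2$.

Regard $e_j$ also as a geodesic in the component $\widetilde Y_j$ of $\widetilde S\setminus\tilde q$ which it crosses, and let $\tilde\varphi$ be the equivariant pleating map on the union of all components. Fix $j\ne i$. Consider pairs $x\in e_i$, $y\in e_j$ such that $x$ is $\theta$-thick and $d(\tilde\varphi x,\tilde\varphi y)\le R$. Two non-commuting elements of $\pi_1(S)$ move both image points a bounded distance. So the images are uniformly thick, and hence so is $y$.

Choose $1$-nets of bounded cardinality in the relevant thick parts, and replace $(x,y)$ by a nearby pair of lifted net points. By volume comparison in $\XX$, the resulting pairs fall into a bounded number of $\pi_1(S)$-orbits. An element carrying one such pair to another preserves $\widetilde Y_i$ and $\widetilde Y_j$. It fixes the segment between them in the tree dual to $\tilde q$, so it preserves the Busemann function of $\widetilde Y_i$ at one end of $e_i$. The two corresponding points of $e_i$ are therefore at most $2$ apart. Summing over orbits and over the four values of $j$ proves (2).
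\end{proof}

\section{Unknottedness of the core}

\begin{proposition}\label{product}
For $\rho$ near $\tau$, each $E$ is homeomorphic to $S\times[0,1]$.
\end{proposition}

\begin{proof}
Choose a maximal family of disjoint embedded annuli in $E$ which join distinct curves of $p\cap S$ to $S'$. Cut along them. The Mayer--Vietoris sequence and duality show that \eqref{hom} holds for each resulting piece $E_Y$, relative to its intersections $Y$ with $S$ and $Y'$ with $S'$. In particular $Y$ and $Y'$ are connected. We will show that $\pi_1(Y)\to\pi_1(E_Y)$ is onto. Then $\pi_1(S)\to\pi_1(E)$ is an isomorphism, and $E$ is a product by \cite[Theorem 10.2]{Hem}.

Suppose first that $\pi_1(Y')$ injects into $G$. Then $H_1(Y;\Z G)\cong H_1(Y';\Z G)=0$. A nontrivial subgroup of a surface group has nontrivial abelianization, so $\pi_1(Y)$ also injects into $G$. The frontier of $E_Y$ in $\overline N$ is therefore incompressible, and $\pi_1(E_Y)$ injects into $G$. The isomorphism on $H_0(\,\cdot\,;\Z G)$ shows that $\pi_1(Y)$ and $\pi_1(E_Y)$ have the same image, as required.

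Otherwise, the loop theorem gives an essential simple closed curve $d\subset Y'$ which is trivial in $G$. It is non-peripheral, since the curves of $p$ are nontrivial in $G$.

No non-peripheral element of $\pi_1(Y')$ is conjugate into a marked cusp of $Q$. Such an element would be conjugate in $\pi_1(E_Y)$ to a power of a curve $\beta\in p$ lying in $Y$. If $\beta\subset\partial Y$, this contradicts the malnormality of $\pi_1(S')$. If not, the annulus theorem gives an embedded annulus in $E_Y$ from $\beta$ to $Y'$, contradicting maximality.

Let $d^*$ be the closed geodesic of $d$ in $Q$, or a very short geodesic loop if $d$ is parabolic. The region of $Q$ on the $E^\circ$ side of the adjacent geodesic pants is convex, so we may take $d^*$ in this region. There is a narrow set $\Sigma$ which contains $d^*$ and carries $\pi_1(Y')$. In the loxodromic case, take the image of $(Y')^0$ under a pleated surface realizing $d$. In the parabolic case, take the truncated pleated surfaces of $Y'\setminus d$ and join their two $d$-horocycles by a track passing through $d^*$. Such a track exists because displacement functions are convex.

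The projection of $d^*$ to $N^\circ$ meets $V$ or some $C_\alpha$. In the loxodromic case this is (N3). In the parabolic case it holds because the groups of the remaining cusps inject into $G$. On the other hand, $d^*$ misses the marked cusps and does not pass beyond the geodesic pants. So it has a point below $F_0$ for some free side $F$ other than a pair of pants. By Lemma \ref{neck}, for $\rho$ near $\tau$ all of $\Sigma$ lies below some $F_{k'}$. Hence $\pi_1(Y')$ is conjugate in $\pi_1(E)$ into $\pi_1(F)$.

The group $\pi_1(Y')$ is not cyclic, so it fixes only one vertex of the tree dual to the annuli. Therefore $F\subset Y$, and $\pi_1(Y')$ is conjugate into $\pi_1(Y)$ within $\pi_1(E_Y)$. Let $\widehat E$ be the cover of $E_Y$ associated to $\pi_1(Y)$. Both $Y$ and $Y'$ lift homeomorphically. By Lemma \ref{malnormal} the other components of the preimage of $Y$ are simply connected, so the lifted annuli from $Y'$ end on the compact lift of $Y$. Thus all of $\partial E_Y$ lifts.

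Since $\widehat E$ is aspherical, $H_2(\widehat E)\cong H_2(Y)$. The rank of this group is one less than the number of components of $\partial E_Y$. The lifted components are therefore homologically dependent, which forces $\widehat E$ to be compact with no other boundary. The covering has degree one.
\end{proof}

Fix a compact neighborhood $\VV$ of $\tau$ such that the construction of $N^\circ$ and Proposition \ref{product} apply throughout $\VV_0=\VV\cap\Int AH(M)$. For $\rho\in\VV_0$, the product regions mark the conformal boundary by $\partial_0M$. This defines
\[
X:\VV_0\to\Teich(\partial_0M),\qquad \Phi(X(\rho))=\rho .
\]
The map $X$ is continuous. Indeed, nearby interior points are related by diffeomorphisms which extend to nearly conformal maps at infinity, and under which the embeddings $f_\rho|_K$ are close, hence isotopic.

\begin{lemma}\label{closed}
After shrinking $\VV$, the map $\rho\mapsto X(\rho)|_{\partial_1M}$ extends continuously to $\VV$, with value $X_\tau$ at $\tau$. For every $\rho\in\VV$, the components of its value occur as distinct components of the conformal boundary of $N_\rho$.
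\end{lemma}

\begin{proof}
For a component $S$ of $\partial_1M$, the surface $f_\rho(S)$ is strictly convex if $\VV$ is small. When $\rho\in\VV_0$, the part of $Q$ below it is locally convex and carries $\pi_1(Q)=\pi_1(S)$. So the outward normal rays foliate $E^\circ$, where the metric has not been altered. The conformal structure is thus pulled back by the Gauss map of $f_\rho(S)$, which varies continuously over $\VV$. A double point of a local diffeomorphism persists under perturbation. Since $\VV_0$ is dense near $\tau$, the regions swept out by the open normal rays remain disjointly embedded at the other points of $\VV$.
\end{proof}

\section{Projections of the conformal boundary}

From now on $\pi_1(Q)=\pi_1(S)$.

\subsection{Parabolic curves}

\begin{proposition}\label{cusp}
Let $\alpha\in p$. On any subset of $\VV_0$, the function $\mm_\alpha(X(\rho),\mu)$ is bounded if and only if $1/|\kappa_\alpha(\rho)|$ is bounded.
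\end{proposition}

\begin{proof}
Write $X=X(\rho)$ and $\kappa=\kappa_\alpha(\rho)$. Under either hypothesis, $\ell_\alpha(X)$ is bounded below. For the first this is immediate. For the second, if $\ell_\alpha(X)\to0$ then the length of $\alpha$ in $N_\rho$ tends to zero \cite{Conf}. So $\alpha$ is parabolic at every limit point in $\VV$, and $\kappa\to0$.

Hence some simple closed curve $c$ crossing $\alpha$ has bounded length on $X$. By (N4) it has bounded translation length on $\XX$. Fix a curve $c_0$ which crosses $\alpha$ and misses the rest of $p$. Then $\mm_\alpha(X,\mu)$ is bounded exactly when the distances $d_Z(c,c_0)$, for $\alpha\subset\partial Z$, are uniformly bounded. Each side of $\alpha$ is a boundary component $\Delta_\pm$ of a component $Y_\pm$ of $S\setminus\alpha$. Put $\cA_\pm=\cA(Y_\pm,\Delta_\pm)$. By Theorem \ref{MS}, the following two claims prove the proposition.

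\medskip\noindent
\emph{Claim 1. If the arcs of $c$ and $c_0$ are at bounded distance in $\cA_+$ and in $\cA_-$, then $2\pi/|\kappa|=d_\alpha(c,c_0)+O(1)$.}

Fix a lift $\tilde\alpha$, with horoball $B$, and identify $\partial B$ with $\C$ using $w$. Let $\widetilde Y_\pm$ be the adjacent lifts of $Y_\pm$. For a boundary line $u\ne\tilde\alpha$ of $\widetilde Y_\pm$, let $z(u)\in\C$ be the foot of the arc from $\tilde\alpha$ to $u$. Thus $z(\alpha u)=z(u)+1$. A lift $\tilde c$ crossing $\tilde\alpha$ leaves $\widetilde Y_\pm$ through lines $u_\pm$. Put
\[
D(\tilde c)=z(u_+)-z(u_-).
\]
By Lemma \ref{ear}(1), we can choose $\tilde c$ with $D(\tilde c)=O(1)$.

For a lift $\tilde c_0$, leaving through lines $u^0_\pm$, we have
\begin{equation}\label{meridian}
D(\tilde c_0)=\pm2\pi i/\kappa+O(1).
\end{equation}
To see this, draw $c_0$ on $f(\partial K)$ with bounded length. Its arcs in the free sides lift to paths of bounded length between distinct horoballs, so they start within bounded distance of their feet. Its arcs across the annulus $f(K)\cap\partial T_\alpha$ have bounded displacement in $w$. To move $c_0$ onto $S\subset\partial K_\rho$, we push each of the latter arcs across $T_\alpha$. This adds one meridian, which gives \eqref{meridian}.

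On each side, the boundary lines other than $\tilde\alpha$ are linearly ordered, and $\alpha$ moves them forward. Define an integer $t(u,v)$ by $\alpha^{t}u\le v<\alpha^{t+1}u$. It is additive up to an error of $1$. Suppose that the arcs from $\tilde\alpha$ to $u$ and $v$ project to disjoint or equal simple arcs. On a pleated surface containing both, the feet for $\alpha^tu$ and $v$ lie within one period of each other on the decorating horocycle. So
\[
z(v)-z(u)=t(u,v)+O(1).
\]
Summing along paths of bounded length in $\cA_\pm$ gives
\[
D(\tilde c)-D(\tilde c_0)=t(u_+^0,u_+)-t(u_-^0,u_-)+O(1).
\]
The ends of $\tilde c$ and $\tilde c_0$ lie behind the lines $u_\pm$ and $u^0_\pm$. So the absolute value of the right side is, up to bounded error, the number of $\langle\alpha\rangle$-translates of $\tilde c_0$ crossed by $\tilde c$. This number is $d_\alpha(c,c_0)+O(1)$, and Claim 1 follows.

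\medskip\noindent
\emph{Claim 2. If $1/|\kappa|$ is bounded, the arcs of $c$ and $c_0$ are at bounded distance in $\cA_\pm$.}

Fix a side and drop the sign. Choose triangulations $T$ and $T_0$ of $Y$ containing the arcs of $c$ and $c_0$ respectively. They are joined by flips \cite{Hat}.

Consider a flip from $T'$ to $T''$, replacing $e'$ by $e''$. As pleated surfaces are $1$-Lipschitz, the length of $e'$ in $\sigma_{T''}$ is at least $\ell(e')$. Increase the length of $e'$ from $\ell(e')$ to that value, keeping the other edges of $T'$ fixed. By the Ptolemy relation \cite{Pen}, the length of $e''$ decreases to $\ell(e'')$. So Lemma \ref{dominate} applies to the quadrilateral at all times. We obtain a continuous path of decorated structures from $\sigma_T$ to $\sigma_{T_0}$, each with a $1$-Lipschitz map to $Q$ taking horodisks into horoballs. The bounds on horocycle lengths hold along the whole path.

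On each of these surfaces, expand the horocycle at $\Delta$ until it touches itself. The tangencies give the shortest arcs from $\Delta$ to $\Delta$. They are simple and mutually disjoint, and by area they have $\ell\le L_1$ for a constant $L_1$. Call a simple arc from $\Delta$ to $\Delta$ \emph{short} if $\ell\le L_1$. The shortest arcs of nearby surfaces are among those of the given surface. So shortest arcs $a$ of $\sigma_T$ and $a_0$ of $\sigma_{T_0}$ are joined in $\cA$ by a path of short arcs.

Apply Lemma \ref{ear}(2), marking the arcs of $c$ with an end on $\Delta$. One of them crosses $a$ a bounded number of times. The arcs of $c_0$ have bounded $\ell$, so they cross $a_0$ a bounded number of times. It therefore suffices to bound the number of short arcs.

A short arc determines an $\langle\alpha\rangle$-orbit of horoballs within $L_1$ of $B$, and distinct arcs give distinct orbits. These horoballs meet the lift $\widetilde E$ of $E^\circ$ preserved by $\pi_1(S)$. Since $1/|\kappa|$ is bounded, $\langle\alpha,m\rangle$ has a fundamental domain of bounded diameter on $\partial B$. By volume comparison, the horoballs within $L_1$ of $B$ fall into a bounded number of $\langle\alpha,m\rangle$-orbits.

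To finish, we check that a horoball $B'\ne B$ cannot meet both $\widetilde E$ and $m^j\widetilde E$ with $j\ge2$. If it did, then by \eqref{slabs} it would cross both lifted free sides bounding the slab $B\cap m\widetilde E$. Then two components of $\widetilde S\setminus\tilde p$ would be adjacent along two different lines, namely those of $B$ and $m^{-1}B'$. This is impossible in the tree dual to $\tilde p$. So each $\langle\alpha,m\rangle$-orbit accounts for at most two short arcs.
\end{proof}

\subsection{Degenerate sides}

\begin{lemma}\label{shortcurve}
Let $W\in\WW$. For every $\rho\in\VV_0$ there is a curve $\beta_\rho\in\CC(W)$ which has bounded length in $N_\rho$ and lies at bounded distance from $\pi_W(X(\rho))$. Given $k$, for $\rho$ near enough to $\tau$ it is represented in $Q$ by a loop above $W_k$ whose length is bounded independently of $k$.
\end{lemma}

\begin{proof}
Let $c$ be the bounded length curve defining $\pi_W(X(\rho))$. If $c\subset W$, take $\beta_\rho=c$ and apply (N4).

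Otherwise apply Lemma \ref{ear} with $q=\partial W$, marking the arcs in $W$. Let $\varphi:W\to Q$ be the pleated surface. Let $\beta_\rho$ be a simple non-peripheral geodesic loop of length at most $L_0$ in the $\theta_0$-thick part of $W^0$. Some arc of $c\cap W$ crosses it a bounded number of times, so $d_W(\beta_\rho,c)$ is bounded. Its image lies in the $\theta_1$-thick part of $N^\circ$. That part misses the $C_\alpha$ and meets $V\setminus\gamma$ within a fixed compact set, so $\beta_\rho$ has bounded length in $N_\rho$.

It remains to show that the narrow set $\varphi(W^0)$ lies above $W_k$ for $\rho$ near $\tau$. At the crossing given by Lemma \ref{ear}(1), one adjacent component is a lift $\widetilde W$ of $W$. Call the other $\widetilde Y$. Each foot is at bounded distance from a horocycle of length one on its surface. Some element $g$ of the stabilizer of $\widetilde Y$, not preserving the line between the two components, moves the foot in $\widetilde Y$ a bounded distance. This element does not preserve $\widetilde W$. As the feet are close in $\XX$, we get a loop of bounded length in $Q$, based on $\varphi(W^0)$, whose class is not in $\varphi_*\pi_1(W)$.

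Suppose that $\varphi(W^0)$ has a point below $W_{k+1}$. By the two parts of Lemma \ref{neck}, for $\rho$ near $\tau$ both $\varphi(W^0)$ and this loop lie below some $W_{k''}$. The fundamental group of that region is a conjugate of $\pi_1(W)$ containing $\varphi_*\pi_1(W)$, hence equal to it. This is a contradiction.
\end{proof}

\begin{proposition}\label{lamination}
For each $W\in\WW$, $\pi_W(X(\rho))\to\lambda_W$ as $\rho\to\tau$ in $\VV_0$.
\end{proposition}

\begin{proof}
Let $\rho_n\to\tau$ and $\beta_n=\beta_{\rho_n}$. Write $|\cdot|$ for length in a fixed hyperbolic metric on $W$. It suffices to show that any limit $\beta$ of $\beta_n/|\beta_n|$ is supported on $\lambda_W$.

By \cite{Ends}, simplicial hyperbolic surfaces exit the end $W\times[0,\infty)$ of $N_\tau$, and are homotopic within it to $W_0$. On each take a shortest curve, moved to the edge of its collar if necessary. We obtain loops $a_j$ of bounded length which lie in a fixed thick part and exit the end. They represent simple curves on $W$ with $|a_j|\to\infty$. After passing to a subsequence, $a_j/|a_j|$ converges to a measure $\lambda$ on $\lambda_W$. After a small homotopy, thicken $a_j$ to an immersed solid torus $S^1\times D^2$ whose distortion and multiplicity are bounded independently of $j$.

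Fix a large $j$, and choose $k$ so that this solid torus lies in $W\times(0,k)$. For large $n$ we may regard it as lying in $Q$. By Lemma \ref{shortcurve}, $\beta_n$ has a representative of bounded length above $W_k$. It also has a representative on $W_0$ of length $O(|\beta_n|)$. Since the curvature is at most $-1$, a ruled homotopy $A_n$ between them has area $O(|\beta_n|)$. By the coarea formula, some loop $S^1\times\{y\}$ of the solid torus meets $A_n$ transversely in at most $C|\beta_n|$ points, counted with multiplicity. Here $C$ is independent of $j$ and $n$.

This number is at least $i(a_j,\beta_n)$. To see this, lift to the cover of $Q$ associated to $\pi_1(W)$. The region below $W_k$ lifts homeomorphically, and the lift of $A_n$ runs from $W_0$ to the complement of this region. Retract the two sides of $W\times[0,k]$ to $W_0$ and $W_k$. Then $A_n$ becomes a singular annulus joining the two ends of $W\times[0,k]$. In the universal cover, a lift of the loop must meet a lift of the annulus whenever their endpoints in $\partial\Hyp^2$ link, and there are $i(a_j,\beta_n)$ orbits of such pairs.

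Letting $n\to\infty$ gives $i(a_j,\beta)\le C$. Dividing by $|a_j|$ and letting $j\to\infty$ gives $i(\lambda,\beta)=0$. Since $\lambda_W$ is minimal and filling, it is the support of $\beta$.
\end{proof}

\section{Proofs of main results}

Lemma \ref{closed} and Propositions \ref{cusp} and \ref{lamination} show that, for $\rho_n\in\VV_0$,
\begin{equation}\label{necessary}
\rho_n\to\tau\quad\Longrightarrow\quad X(\rho_n)\to\nu(\tau).
\end{equation}
We begin with a weak converse.

\begin{lemma}\label{countable}
Let $\mathcal R\subset\VV$ be the set of limits of convergent sequences $\rho_n\in\VV_0$ with $X(\rho_n)\to\nu(\tau)$. Then $\mathcal R$ is countable.
\end{lemma}

\begin{proof}
Let $\rho=\lim\rho_n$ be such a limit. By Proposition \ref{cusp}, every curve of $p$ is parabolic for $\rho$. These curves generate non-conjugate maximal abelian subgroups of $G$, so they give distinct rank one cusps of $N_\rho$. By Lemma \ref{closed}, the conformal boundary of $N_\rho$ contains a copy of $X_\tau$.

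For $W\in\WW$, the curves $\beta_n$ of Lemma \ref{shortcurve} converge to $\lambda_W$ and have bounded length in $N_{\rho_n}$. We claim that $\lambda_W$ is not realized in $N_\rho$. Otherwise, by Theorem \ref{NS}(1), a pleated surface realizes the Hausdorff limit of a subsequence of $\beta_n$. Approximate its lift, uniformly on compact sets, by $\rho_n$-equivariant maps. For any $R$ and all large $n$, each segment of $\beta_n$ of length $R$ is close to a leaf. So a lift of $\beta_n$ maps to an $R$-local $(1,1)$-quasigeodesic. For large $R$ this is a uniform quasigeodesic, so the length of $\beta_n$ in $N_{\rho_n}$ tends to infinity. This proves the claim. By Theorem \ref{NS}(2), $N_\rho$ has a degenerate free side which, with its lamination, is homeomorphic to $(W,\lambda_W)$.

Distinct sides $W,W'\in\WW$ give distinct free sides of $N_\rho$. Otherwise some homeomorphism $W\to W'$, homotopic in $M$ to the inclusion of $W$, carries $\lambda_W$ to $\lambda_{W'}$. Let $H$ be the image of $\pi_1(W)$ in $G$. Both ends of $N_\tau$ lift homeomorphically to $\Hyp^3/\tau(H)$, so $2\chi(H)\le\chi(W)+\chi(W')=2\chi(W)$. If $W$ were compressible, $H$ would be the group of its relative compression body and $\chi(H)>\chi(W)$. So $W$ is incompressible, and $\tau(H)$ is a doubly degenerate surface group with equal ending laminations. No such group exists \cite{Bon}.

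For a surface $F$ of genus $g$ with $n$ boundary components, put $\xi(F)=3g-3+n$. For every point of $AH(M)$, the number of rank one cusps plus the sum of $\xi$ over the free sides equals $-3\chi(M)$. Comparing with $\tau$, we see that the cusps and sides of $N_\rho$ found so far account for this whole sum. All other free sides are therefore pairs of pants. Thus the marked pared homeomorphism type and the end invariants of $\rho$ range over a countable set, and the Ending Lamination Theorem completes the proof.
\end{proof}

\begin{proposition}\label{join}
Suppose that $\rho_n\in\Int AH(M)$ converges to $\tau$ and that $X_n'\to\nu(\tau)$. Then for large $n$ there are paths in $\Int AH(M)$ from $\rho_n$ to $\Phi(X_n')$ which converge uniformly to $\tau$.
\end{proposition}

\begin{proof}
By \eqref{necessary}, $X(\rho_n)\to\nu(\tau)$. On $\partial_0M\setminus\partial_1M$, apply Lemma \ref{paths}(1) to $X(\rho_n)$ and to $X'_n$, and join the new endpoints by Lemma \ref{paths}(2). For fixed $J$, $\delta=1/J$ and $U_W$, this is possible for all large $n$, and along the resulting path $\mm_\alpha>J$ and $\pi_W\in U_W$. On $\partial_1M$ use a Teichm\"uller geodesic. Letting $J$ grow and the $U_W$ shrink slowly, we obtain paths $X_n^t$ from $X(\rho_n)$ to $X'_n$ such that $X_n^{t_n}\to\nu(\tau)$ for every choice of $t_n$.

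Fix a metric on $AH(M)$. By Lemma \ref{countable} there are arbitrarily small $r>0$ such that the closed $r$-ball about $\tau$ lies in $\VV$ and no point of $\mathcal R$ is at distance $r$ from $\tau$. Suppose that, for infinitely many $n$, the path $\Phi(X_n^t)$ reaches distance $r$ from $\tau$, for the first time at $t_n$. By uniqueness of path lifting for $\Phi$, we have $X(\Phi(X_n^t))=X_n^t$ for $t\le t_n$. A subsequence of $\Phi(X_n^{t_n})$ therefore converges to a point of $\mathcal R$ at distance $r$ from $\tau$. This contradicts the choice of $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
One direction is \eqref{necessary}. For the other, density gives a sequence in the interior converging to $\tau$, and Proposition \ref{join} applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{unique} and \ref{main}]
If $\tau$ were not uniquely approachable, there would be a neighborhood $U$ and interior sequences $\rho_n,\rho_n'\to\tau$ such that no path in $U\cap\Int AH(M)$ joins $\rho_n$ to $\rho_n'$. By \eqref{necessary}, this contradicts Proposition \ref{join} with $X_n'=X(\rho_n')$.

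Given an open neighborhood $U$ of $\tau$, choose an open $U'\subset U$ as in the definition of unique approachability. Let $U''$ be the path component of $U\cap\Int AH(M)$ containing $U'\cap\Int AH(M)$. By density, $U'$ lies in the closure of $U''$. So $U'\cup U''$ is a connected neighborhood of $\tau$ contained in $U$. This proves Theorem \ref{unique}. Quasiconformally rigid points satisfy condition (a), so Theorem \ref{main} follows.
\end{proof}

\end{document}
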